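\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\UU}{\mathcal{U}}
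\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{A gonality theorem for varieties of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact place where the weight one syzygies of a line bundle stop in a sufficiently positive embedding of a smooth complex projective variety. In particular, the Green--Lazarsfeld non-vanishing theorem gives the precise length of the linear strand in every dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The gonality conjecture of Green and Lazarsfeld \cite{GL}, proved by Ein and Lazarsfeld in \cite{EL3}, says that the linear strand in the resolution of a curve of large degree stops at the place predicted by a pencil of least degree. This paper establishes the corresponding statement for smooth projective varieties of every dimension.

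To fix notation, consider a smooth complex projective variety $X$ of dimension $n$ and line bundles $A$, $P$ and $B$ on $X$, with $A$ ample. Put
\[ L_d \ = \ dA + P, \qquad r_d \ = \ h^0(X, L_d) - 1. \]
The Koszul cohomology group $K_{p,q}(X,B;L_d)$ is the space of minimal $p^{\text{th}}$ syzygies of degree $p+q$ of the module $\bigoplus_m H^0(X, B+mL_d)$ over $\Sym H^0(X,L_d)$. We omit $B$ when it is trivial. The groups $K_{p,1}(X;L_d)$ form the linear strand of the resolution of $X \subseteq \PP^{r_d}$.

The classical source of linear syzygies is the non-vanishing theorem of Green and Lazarsfeld \cite[Appendix]{Green}: if $L = M_1 + M_2$ and both $M_i$ have at least two sections, then
\[ K_{p,1}(X;L) \ \neq \ 0 \quad \text{for} \quad p \ = \ h^0(M_1) + h^0(M_2) - 3. \]
The gonality theorem asserts that on a curve of large degree nothing lies beyond the largest of these values. In higher dimensions, Ein, Lazarsfeld and Yang \cite{ELY} and Agostini \cite{Agostini} related $K_{p,1}(X,B;L_d)$ for \emph{fixed} $p$ to the geometry of $B$. On a curve, duality converts such information into the length of the linear strand. When $n \ge 2$ it leads instead to the end of the row of weight $n$. For the end of the row of weight one, Ein and Lazarsfeld \cite{EL2} and Park \cite{Park1}, \cite{Park2} determined the order of magnitude: the last non-zero group occurs at $p = r_d - \Theta(d^{n-1})$. Exact values have been conjectured for Veronese varieties \cite{EL2}, for toric surfaces \cite{CCDL}, and for symmetric products of curves \cite{NW}. We determine this value for all $X$ and $B$.

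For an effective divisor $D$ on $X$, write
\[ \deg D \ = \ A^{n-1}\cdot D, \qquad c(D) \ = \ h^0(X, B+D) - h^0(X,B). \]
Let $\delta$ be the least degree of an effective divisor with $c(D) > 0$, and let $\DD$ be the set of effective divisors of degree $\delta$ with $c(D) > 0$. When $B = \OO_X$ these are the divisors of least degree that move in a pencil, so that $\delta$ plays the role of the gonality. Define
\[ \ell(d) \ = \ \max_{D \in \DD} \ \big\{\, h^0(X, L_d - D) + c(D) - 2 \,\big\}. \]
For large $d$ this is a polynomial in $d$, and $r_d - \ell(d)$ has leading term $\delta d^{n-1}/(n-1)!$.

Our main result is
\begin{theoremalpha} \label{ThmA}
If $d \gg 0$, then $K_{p,1}(X,B;L_d) = 0$ for every $p > \ell(d)$.
\end{theoremalpha}

A variant of the Green--Lazarsfeld construction shows that the bound is always attained.

\begin{theoremalpha} \label{ThmB}
If $d \gg 0$, then $K_{\ell(d),1}(X,B;L_d) \neq 0$.
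\end{theoremalpha}

For $B = \OO_X$ we obtain the gonality theorem in arbitrary dimension.

\begin{corollaryalpha} \label{CorC}
If $d \gg 0$, then $K_{p,1}(X;L_d) \neq 0$ if and only if
\[ 1 \ \le \ p \ \le \ \max \big\{\, h^0(M_1) + h^0(M_2) - 3 \,\big\}, \]
the maximum being taken over all decompositions $L_d = M_1 + M_2$ with $h^0(M_i) \ge 2$. It is attained with $M_1 = \OO_X(D)$, where $D$ has least degree among the divisors that move in a pencil.
\end{corollaryalpha}

By duality, the two theorems also locate the beginning of the row of weight $n$.

\begin{corollaryalpha} \label{CorD}
Assume that $n \ge 2$ and $H^{n-1}(X,B) = 0$. For $d \gg 0$, the least $p$ with $K_{p,n}(X,B;L_d) \neq 0$ is
\[ \min_D \ \big\{\, h^0(D, L_d) - h^{n-1}(D,B) \,\big\} \ - \ n + 1, \]
where $D$ runs over the effective divisors of least degree with $H^{n-1}(D,B) \neq 0$.
\end{corollaryalpha}

The proofs in \cite{EL3} and \cite{ELY} apply Serre vanishing on a fixed symmetric or Cartesian product of $X$. That is not directly possible here, since the number of factors would grow like $d^{n-1}$. We describe the substitute in the simplest case, where $X$ is a surface and $B = \OO_X$.

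Put $V = H^0(X,L_d)$, and let $Q$ be the quotient of $V^* \otimes \OO_X$ by $L_d^{-1}$. An element of $K_{r_d-k,1}$ is a section of $\Lambda^k Q$ modulo $\Lambda^k V^*$. The basic example comes from a rational function $f$ with polar divisor $D$. The Pl\"ucker vector $\omega_D$ of the linear span of $D$ vanishes along $D$ as a section of $\Lambda^k Q$, so $f\omega_D$ is regular. However, a sum of many such terms, with $D$ varying, does not single out any one divisor.

We therefore cut $X$ by generic curves of a fixed large degree and pass to the initial term of the syzygy for the resulting filtration of $V$. This distributes the $k$ exterior factors among the curves and one remaining copy of $X$. If $k$ is too small, a bounded number of these pieces account for the shortage. At the same time, a positive proportion of the curves receive so few factors that, on their symmetric products, the syzygy is supported at cycles that determine divisors $D \in \DD$. Comparing the two kinds of pieces shows that only those $D$ occur for which the deficient pieces are in special position. Such $D$ may well exist, but they move when the deficient pieces do. Now the initial term is a polynomial of degree $O(d)$ in the equations of the deficient pieces, while it has degree of order $d^2$ along the symmetric products. This disparity prevents the support from moving, and so the support is empty.

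The initial terms are constructed in \S 1. They are controlled by Rekuski's theorem \cite{Rekuski} on the stability of kernel bundles. Section 2 studies the divisors in $\DD$; the count there is modelled on the proof of Green's vanishing theorem \cite[3.a.1]{Green}. In \S 3 we use the description of syzygies on symmetric products due to Voisin \cite{Voisin} and Ein--Lazarsfeld \cite{EL3}. Theorem \ref{ThmA} is proved in \S 4, and the remaining statements in \S 5.

\section{Restricting syzygies to complete intersections}

When $n=1$, Theorem \ref{ThmA} is Serre dual to the main vanishing theorem of \cite{EL3}. So in \S\S 1--4 we assume that $n \ge 2$. Replacing $A$ by a multiple, and treating the finitely many resulting choices of $P$ separately, we also assume that $A$ is very ample. The set $\DD$ is closed in the projective scheme of effective divisors of degree $\delta$. In particular its members lie in finitely many numerical classes, and $c(D)$ is bounded on $\DD$.

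Let $L$ be a globally generated line bundle on a smooth projective variety $Y$, and put $V = H^0(Y,L)$. Denote by $x$ the tautological section of $L \otimes V^*$, and by $Q$ the cokernel of $x : L^{-1} \to V^* \otimes \OO_Y$. There are exact sequences
\begin{equation} \label{Koszul}
0 \lra L^{-1} \otimes \Lambda^{j-1} Q \lra \Lambda^j V^* \otimes \OO_Y \lra \Lambda^j Q \lra 0,
\end{equation}
and $s \mapsto x \wedge s$ identifies $\Lambda^j Q$ with the kernel of wedge product with $x$ on $L \otimes \Lambda^{j+1}V^*$. If $r = \dim V - 1$, then $\Lambda^{r-k}Q^* \otimes L \cong \Lambda^k Q$. So the Koszul complex gives
\begin{equation} \label{Kp1}
K_{r-k,1}(Y,B;L) \ \cong \ \coker\Big( H^0(B) \otimes \Lambda^k V^* \lra H^0(B \otimes \Lambda^k Q) \Big).
\end{equation}
We use Green's vanishing theorem \cite[3.a.1]{Green} in the following form. If $B'$ is a line bundle and $W \subseteq V$ is a subspace with $\dim W \ge k + h^0(B')$, then
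\begin{equation} \label{Green}
x \wedge \ : \ H^0(B') \otimes \Lambda^k W^* \lra H^0(B'+L) \otimes \Lambda^{k+1}W^* \quad \text{is injective.}
\end{equation}

\subsection*{Constants}
Fix $c_0>0$ such that $c_0A \pm B$ and $c_0 A \pm P$ are ample, and put
\[ \lambda = 2n(\delta+2), \qquad \eta = \frac{1}{32n(\delta+1)}, \qquad \eps = \eta^{n-1}. \]
Next fix a large integer $h$, and put $a = \lfloor h/8\delta \rfloor$. We require that $h \ge c(D)$ for all $D \in \DD$, that Lemma \ref{Extension}(i) below hold, and that
\begin{equation} \label{h}
h \ge \frac{4\lambda}{\eps}, \qquad a \ge \delta, \qquad a + c_0 \le \frac{h}{4\delta}, \qquad h^0(X,aA) > (\delta+1)h^{n-1}.
\end{equation}
After $h$ we choose a large integer $d_0$, and finally we take $d \gg d_0$.

An \emph{equation} is an element of $H^0(X,hA)$. A \emph{complete intersection} is a smooth variety $Y \subseteq X$ of dimension $m \ge 1$ cut out by $n-m$ equations; we allow $Y = X$. The Koszul complex and Kodaira vanishing show that
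\begin{equation} \label{Kodaira}
H^0(X,B') \cong H^0(Y,B') \quad \text{for } B' = tA \text{ or } B + tA, \ \ 0 \le t \le a.
\end{equation}
Every $D \in \DD$ is contained in a member of $|\delta A|$, so no such $D$ contains $Y$.

Let $\kk \subset \CC$ be a countable algebraically closed field over which $X$, $A$, $B$ and $P$ are defined. An equation is \emph{generic} if its coordinates in a $\kk$-rational basis are algebraically independent over $\kk$ and over all the equations chosen before it. Any two tuples of generic equations of the same length are conjugate under $\operatorname{Aut}(\CC/\kk)$. Hence a bound obtained for one generic configuration holds for all configurations of the same combinatorial type.

For a complete intersection $Y$ of dimension $m$, put
\[ w(Y,e) \ = \ \frac{h^{n-m}e^{m-1}}{(m-1)!}, \qquad \chi_D(Y,e) \ = \ \chi(Y,L_e) - \chi(Y,L_e - D). \]
We take $d_0$ so large that the following hold for all $e \ge d_0$, all $Y$ and all $D \in \DD$. The bundle $L_e$ is very ample, $L_e$ and $L_e - D$ have no higher cohomology on $Y$, the map $H^0(X,L_e) \to H^0(Y,L_e)$ is surjective, and
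\begin{equation} \label{chi}
\chi_D(Y,e) \ = \ h^0(D \cap Y, L_e) \ \le \ \Big(\delta + \frac{1}{4n}\Big) w(Y,e).
\end{equation}
A few more lower bounds on $d_0$, independent of $d$, will appear in this section.

Slopes on $Y$ are taken with respect to $A$ and normalized so that $\mu(A) = 1$. Rekuski \cite{Rekuski} proved that if $Y$ is a smooth projective variety with a very ample divisor $A$, and $P$ is a line bundle, then the kernel bundle of $P + eA$ is $A$-slope stable for $e \gg 0$. (For curves see \cite{EL1}.) Combining this with Riemann--Roch, we may assume that for generic $Y$ and $e \ge d_0$ the bundle $Q$ associated to $L_e|_Y$ is semistable, with
\begin{equation} \label{slope}
0 \ < \ \mu(Q) \ \le \ \frac{2n}{w(Y,e)}.
\end{equation}
Recall that in characteristic zero, tensor products and exterior powers of semistable bundles are semistable.

\subsection*{States}
A \emph{piece} is a triple $\alpha = (Y,e,j)$, where $Y$ is a generic complete intersection, $d_0 \le e \le d$ and $j \ge 0$. We call $e$ its \emph{degree} and $j/w(Y,e)$ its \emph{density}. It is \emph{light} if its density is at most $\delta+1$. We write $V_\alpha = H^0(Y,L_e)$, and define $x_\alpha$ and $Q_\alpha$ accordingly.

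A \emph{system} is a finite set of pieces, some of which are declared \emph{active}. The active pieces are required to have density at most $\delta + 2$ and to form a rooted tree. The variety of the root is $X$, and the variety of each child is cut out from that of its parent by an equation of its own. Put
\[ \WW \ = \ \bigotimes_\alpha \Lambda^{j_\alpha} V_\alpha^*, \]
the product being over all pieces. Let $\WW_\alpha$ be the bundle on $Y_\alpha$ obtained by replacing the factor of $\alpha$ with $\Lambda^{j_\alpha}Q_\alpha$.

Let $B'$ be either $B$ or $B + aA$. A \emph{state} with coefficients in $B'$ is a family of sections
\[ s_\alpha \ \in \ H^0(Y_\alpha, B' \otimes \WW_\alpha) \qquad (\alpha \text{ active}) \]
with the following property: if $\alpha$ is a child of $\beta$, then $s_\alpha$ and $s_\beta|_{Y_\alpha}$ have the same image once both factors are replaced by their quotients. Every element of $H^0(X,B') \otimes \WW$ defines a state; these states and their components are called \emph{constant}. The coefficients are in $B$ unless we say otherwise.

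\begin{lemma} \label{Propagation}
Let $s$ be a state with coefficients in $B'$, and let $\alpha$ be a child of $\beta$.
\begin{enumerate}
\item[(i).] If $s_\beta = 0$ then $s_\alpha = 0$. This remains true if the bound on the density of $\alpha$ is replaced by the conditions $e_\alpha = e_\beta + h$ and $j_\alpha \le (\delta+1)w(Y_\beta, e_\alpha)$.
\item[(ii).] If $e_\alpha \ge \eps d/2$ and $s_\alpha = 0$, then $s_\beta = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $w(Y_\beta,e)/w(Y_\alpha,e) \le e/h$. The bundle $Q_\beta|_{Y_\alpha}$ is an extension of a trivial bundle by the bundle $Q$ associated to $L_{e_\beta}|_{Y_\alpha}$. So \eqref{slope} gives
\[ \mu_{\max}\big(\Lambda^i Q_\beta|_{Y_\alpha}\big) \le \lambda e_\beta/h \quad (i \le j_\beta), \qquad \mu\big(\Lambda^i Q_\alpha\big) \le \lambda \quad (i \le j_\alpha). \]
Under the alternative hypothesis of (i), the second bound becomes $\lambda e_\alpha/h$.

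If $s_\beta = 0$, then by \eqref{Koszul} the components of $s_\alpha$ are sections on $Y_\alpha$ of
\[ (B' - L_{e_\beta}) \otimes \Lambda^{j_\alpha}Q_\alpha \otimes \Lambda^{j_\beta - 1}Q_\beta. \]
The maximal slope of this bundle is at most $a + 2c_0 + \lambda + 2\lambda e_\beta/h - e_\beta$. This is negative because $2\lambda/h \le 1/2$ and $e_\beta \ge d_0$, which proves (i).

If $s_\alpha = 0$, the components of $s_\beta|_{Y_\alpha}$ are sections of
\[ (B' - L_{e_\alpha}) \otimes \Lambda^{j_\alpha - 1}Q_\alpha \otimes \Lambda^{j_\beta}Q_\beta, \]
whose maximal slope is at most $a + 2c_0 + \lambda + \eps d/4 - \eps d/2 < 0$. Thus $s_\beta$ vanishes on $Y_\alpha$, and its components are sections on $Y_\beta$ of $(B' - hA) \otimes \Lambda^{j_\beta}Q_\beta$. This bundle is semistable of slope at most $a + c_0 + \lambda - h < 0$.
\end{proof}

By (i), a state is constant as soon as its root component is. We need a test for this that involves no choice of a constant to subtract. Fix a $\kk$-rational basis of $H^0(X,B)$, and let $b = h^0(X,B)$. For $y_0, \ldots, y_b \in X$, let $\Delta_l$ be the determinant of the values of this basis at the points other than $y_l$. Writing $(X,e,j)$ for the root, and $x$ and $s_0$ for its tautological section and its component of $s$, define
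\[ \Gamma_s(y_0, \ldots, y_b) \ = \ \sum_{l=0}^b (-1)^l \Delta_l \cdot x(y_0) \wedge \cdots \wedge x(y_b) \wedge s_0(y_l). \]
We view $\Gamma_s$ as a multilinear form with values in the sections of $(B+L_e)^{\boxtimes (b+1)}$. It takes $j+b+1$ arguments from $H^0(X,L_e)$, and $j_\alpha$ arguments from $V_\alpha$ for every other piece $\alpha$.

\begin{lemma} \label{Gamma}
A state $s$ is constant if and only if $\Gamma_s = 0$.
\end{lemma}

\begin{proof}
Cramer's rule shows that $\Gamma_s$ vanishes for constant $s$. For the converse we may ignore the factors other than that of the root. Put $V = H^0(X,L_e)$. Since $j = O(e^{n-1})$, we may assume that $\dim V \ge (j+3)(b+1)$. Choose $j+1$ sets $T_0, \ldots, T_j$ of $b$ general points each, and let $(T_i)$ be the ideal of $\Lambda V^*$ generated by the vectors $x(y)$ with $y \in T_i$.

Taking $\{y_1, \ldots, y_b\} = T_i$ in the relation $\Gamma_s = 0$, we find $\omega_i \in H^0(B) \otimes \Lambda^j V^*$ such that $s_0 \equiv \omega_i$ modulo $(T_i)$ at a general point of $X$. By \eqref{Green}, $\omega_i \equiv \omega_{i'}$ modulo $(T_i) + (T_{i'})$. These ideals are generated by disjoint subsets of a basis. Comparing coefficients of monomials, we obtain a single $\omega$ with $\omega \equiv \omega_i$ modulo $(T_i)$ for all $i$. At a general point, $s_0 - \omega$ is then an element of degree $j$ in an exterior algebra that lies in $j+1$ ideals generated by disjoint subsets of a basis. Hence it is zero.
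\end{proof}

The next lemma constructs the initial terms.

\begin{lemma} \label{Splitting}
Let $s$ be a non-constant state, and let $\alpha = (Y,e,j)$ be a light active piece with $\dim Y \ge 2$ and $e \ge d_0 + h$. Let $u$ be a generic equation. For some $0 \le i \le j$ there is a non-constant state $s^{\mathrm{new}}$ on the system obtained by replacing $\alpha$ with
\[ \alpha' = (Y, \, e-h, \, j-i) \quad \text{and} \quad \alpha'' = (Y \cap \{u = 0\}, \, e, \, i). \]
Here $\alpha'$ takes the place of $\alpha$ in the tree, while $\alpha''$ is a child of $\alpha'$ if it is light and is inactive otherwise.

Moreover $\Gamma_{s^{\mathrm{new}}}$ is obtained, up to sign, by evaluating $\Gamma_s$ on arbitrary lifts to $V_\alpha$ of the arguments from $V_{\alpha''}$, and on $u$ times the arguments from $V_{\alpha'}$. If $\alpha$ is the root, the result must be divided by $u(y_0)\cdots u(y_b)$.
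\end{lemma}

We say that $\alpha$ has been \emph{split}, and we call $\alpha'$ the \emph{remainder}.

\begin{proof}
Work in the exterior algebra of $\bigoplus V_\beta^*$, and put $\gamma_\beta = x_\beta \wedge s_\beta$. A state is the same thing as a family of sections $\gamma_\beta$, of the appropriate multidegrees, such that
\begin{equation} \label{StateEq}
x_\beta \wedge \gamma_\beta = 0, \qquad x_\beta \wedge \gamma_{\beta'} + x_{\beta'} \wedge \gamma_\beta = 0.
\end{equation}
The second equation is imposed for each edge $\{\beta,\beta'\}$, on the smaller of the two varieties.

Choose a splitting $V_\alpha = uV_{\alpha'} \oplus V_{\alpha''}$, and a complement to $uH^0(Y,B+L_{e-h})$ in $H^0(Y,B+L_e)$. These give decompositions
\[ x_\alpha = ux' + x'', \qquad \gamma_\alpha = u\gamma' + \gamma''. \]
Here $x' = x_{\alpha'}$, and $x''$ restricts to $x_{\alpha''}$ on $Y_{\alpha''}$. The section $\gamma''$ is determined by its restriction to $Y_{\alpha''}$. Grade everything by the number of factors from $V_{\alpha''}^*$. Let $\gamma'_i$ and $\gamma_{\beta,i}$ (for $\beta \ne \alpha$) be the components with $i$ such factors, and let $\gamma''_i$ be the component with $i+1$. Together they form the part of \emph{weight} $i$. Subtract a constant from $s$ so as to make the lowest occurring weight $i$ as large as possible. This does not change $\Gamma_s$.

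Consider the terms of $x_\alpha \wedge \gamma_\alpha = 0$ with $i$, $i+1$ and $i+2$ factors from $V_{\alpha''}^*$. The first gives $x' \wedge \gamma'_i = 0$ on $Y$. Dividing the second by $u$, and restricting the second and third to $u=0$, we get
\[ x' \wedge \gamma''_i + x'' \wedge \gamma'_i = 0, \qquad x'' \wedge \gamma''_i = 0 \qquad \text{on } Y_{\alpha''}. \]
In the same way, the lowest terms of the other equations \eqref{StateEq} give those for the new tree, with $\alpha'$ in place of $\alpha$. These equations exclude $i = -1$ and $i = j+1$. So the part of weight $i$ is a state on the new system, with $\alpha''$ temporarily regarded as active. The remainder has density at most $\delta + 2$ if $d_0$ is large.

This new state is not constant. Indeed, an element $\omega \in H^0(B) \otimes \WW$ with $i$ factors from $V_{\alpha''}^*$ defines an old state whose lowest part has weight $i$ and is the new constant state $\omega$. If our new state were of this form, subtracting $\omega$ would increase $i$. Lemma \ref{Propagation}(i), in its alternative form for the new edge, now shows that the root component is not constant. The state therefore stays non-constant if $\alpha''$ is made inactive.

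Finally, $\Gamma_s$ has no component with fewer than $i$ factors from $V_{\alpha''}^*$. Its component with exactly $i$ factors is $\Gamma_{s^{\mathrm{new}}}$, multiplied by $\prod u(y_l)$ if $\alpha$ is the root. This gives the last assertion.
\end{proof}

\subsection*{Operators on curves}
Let $(C,e,j)$ be a piece with $\dim C = 1$, and let $C_j$ be the $j^{\text{th}}$ symmetric product. As in \cite{EL3}, there are line bundles $\SSS$ and $\NN_e$ on $C_j$ with
\[ H^0(\SSS) = \Sym^j H^0(C,A), \qquad H^0(\NN_e) = \Lambda^j H^0(C,L_e), \qquad \NN_{e+1} = \NN_e \otimes \SSS. \]
The bundle $\SSS$ is ample and globally generated. Put $\RR = \bigoplus_{t \ge 0} H^0(C_j, \SSS^t)$. An element $\varphi \in \RR_t$ defines a map
\[ \Lambda^j H^0(C,L_{e-t}) \lra \Lambda^j H^0(C,L_e), \]
which takes $\Lambda^j H^0(L_{e-t} - y)$ into $\Lambda^j H^0(L_e - y)$ for every $y \in C$. By transposition, $\varphi$ takes a state $s$ to a state $\varphi s$ in which $(C,e,j)$ is replaced by $(C,e-t,j)$, and $\Gamma_{\varphi s} = \varphi\Gamma_s$. Likewise an element of $H^0(X,aA) \otimes \RR_t$ takes $s$ to a state with coefficients in $B + aA$.

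\begin{lemma} \label{Lowering}
Let $s$ be a non-constant state, and let $(C,e,j)$ be a light piece with $\dim C = 1$ and $e > d_0$. There is a section $\tau \in H^0(X,A)$, defined over $\kk$, such that $\tau^{\otimes j}s$ is non-constant.
\end{lemma}

\begin{proof}
Since $j$ is bounded, the map $\RR_1 \otimes H^0(\NN_{e-1}) \to H^0(\NN_e)$ is surjective if $d_0$ is large. By \eqref{Kodaira}, the elements $\tau^{\otimes j}$ with $\tau$ defined over $\kk$ span $\RR_1$. So one of them does not kill $\Gamma_s$.
\end{proof}

Note that $\tau^{\otimes j}$ acts on $\Gamma_s$ by multiplying each of the $j$ arguments by $\tau$.

\section{Divisors of least degree}

We first show that a small special divisor on a complete intersection curve determines a member of $\DD$. For related results on extending pencils from a divisor, see \cite{Serrano}.

Let $C$ be a complete intersection curve. We say that an effective divisor $Z$ on $C$ is \emph{close} to $D \in \DD$ if $Z$ and $D|_C$ have a common part of degree at least $(\delta - \frac14)h^{n-1}$. This is a closed condition on the pair $(Z,D)$.

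\begin{lemma} \label{Extension}
Assume that $\deg Z \le (\delta + \frac14)h^{n-1}$.
\begin{enumerate}
\item[(i).] $Z$ is close to at most one member of $\DD$.
\item[(ii).] Let $0 \neq \sigma \in H^0(X,aA)$ and $g \in H^0(X,B+aA)$. Suppose that $(g/\sigma)|_C$ lies in $H^0(C,B+Z)$ but not in $H^0(C,B)$. Then the polar divisor of $g/\sigma$ belongs to $\DD$, and $Z$ is close to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ and $E'$ be effective divisors without common components, neither containing $C$. Then $n-2$ general linear combinations of the equations of $C$ cut $E \cap E'$ in a finite complete intersection scheme containing $E \cap E' \cap C$. So the common part of $E|_C$ and $E'|_C$ has degree at most
\begin{equation} \label{common}
h^{n-2} \, \big( E \cdot E' \cdot A^{n-2} \big).
\end{equation}

If $Z$ is close to distinct divisors $D_1, D_2 \in \DD$, then $D_1|_C$ and $D_2|_C$ have a common part of degree at least $(\delta - \frac34)h^{n-1}$. But the common part of $D_1$ and $D_2$ has degree at most $\delta - 1$. Applying \eqref{common} to the residual divisors gives the upper bound $(\delta-1)h^{n-1} + O(h^{n-2})$, with a constant independent of $h$. This proves (i) for large $h$.

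For (ii), let $D$ and $D' \sim B + D$ be the divisors of poles and zeros of $g/\sigma$. Neither contains $C$. We have $c(D) > 0$, so $\deg D \ge \delta$. Since $\deg D \le a \cdot A^n$, the Hodge index theorem gives $D^2 \cdot A^{n-2} \le a \deg D$. Hence $D \cdot D' \cdot A^{n-2} \le (a+c_0)\deg D$. By \eqref{common} and \eqref{h}, the polar divisor of $(g/\sigma)|_C$ has degree at least
\[ \Big(1 - \frac{1}{4\delta}\Big) h^{n-1} \deg D. \]
It is contained in both $Z$ and $D|_C$. This forces $\deg D = \delta$, and shows that $Z$ is close to $D$.
\end{proof}

A \emph{test family} is a list of active pieces $\alpha_i = (Y_i,e_i,j_i)$ of a system, all of degree less than $d_0 + h$. List the equations that define the $Y_i$, each one once. They form a generic point $\uu$ of an affine space $\Aff = H^0(X,hA)^\nu$. Let $\Aff^\circ \subseteq \Aff$ be the open set over which the $Y_i$ and their ancestors in the tree remain smooth of the expected dimension. The spaces $V_i = H^0(Y_i,L_{e_i})$ and
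\[ \UU \ = \ \bigotimes_i \Lambda^{j_i} V_i^* \]
form vector bundles over $\Aff^\circ$. Write $x_i$ for the tautological sections, and $\sigma_D$ for an equation of the divisor $D$.

We say that a point $\vv \in \Aff^\circ$ is \emph{special} for $D \in \DD$ if there is an element
\[ G \in H^0(X,B+D) \otimes \UU, \qquad G \notin \sigma_D \cdot H^0(X,B) \otimes \UU, \]
such that $x_i \wedge G$ vanishes on the scheme $D \cap Y_i$ for every $i$. The schemes $D \cap Y_i$ are flat over $\DD \times \Aff^\circ$, and the excluded subspace has constant dimension and always satisfies the vanishing conditions. So by semicontinuity the special pairs $(D,\vv)$ form a closed set.

\begin{proposition} \label{NonSpecial}
Let $D \in \DD$, and assume that
\begin{equation} \label{Deficient}
\sum_i \max\big\{\, \chi_D(Y_i,e_i) - j_i, \ 0 \,\big\} \ \ge \ c(D).
\end{equation}
Then a general point of $\Aff^\circ$ is not special for $D$.
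\end{proposition}

\begin{proof}
Put $c = c(D)$, and fix a complement $F$ to $\sigma_D H^0(X,B)$ in $H^0(X,B+D)$, so that $\dim F = c$. Since $D$ has least degree, no non-zero element of $F$ vanishes on a component of $D$.

\emph{Step 1: General position.} Let $T$ be an irreducible variety of dimension at least $2$ on which no non-zero element of $F$ vanishes. Then the same holds for the intersection of $T$ with a general member of $|h'A|$, provided that $h' \ge c$. Indeed, this intersection is irreducible and passes through $c$ general points of $T$.

Choose generally all the equations that define varieties of dimension at least $2$. If $Y_i$ is a curve, put $C_i = Y_i$. Otherwise cut $Y_i$ down to a curve $C_i$ by general hypersurfaces of large degrees. Since $D \cap Y_i$ is Cohen--Macaulay, we can arrange that no non-zero section of $L_{e_i}$ on $D \cap Y_i$ vanishes on $D \cap C_i$. In both cases, with $\xi_i = D|_{C_i}$,
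\begin{equation} \label{rank}
\dim V_i / V_i(-\xi_i) \ = \ \chi_D(Y_i,e_i).
\end{equation}
Each $C_i$ is a general member of a series $|h'A|$, with $h' \ge c$, on a surface $S$ such that no non-zero element of $F$ vanishes on a component of $D \cap S$. We are free to choose the $C_i$ one after another.

Fix a subspace $F' \subseteq F$. We claim that for general $C_i$, every subdivisor $\xi' \le \xi_i$ imposes $\min\{\deg \xi', \dim F'\}$ conditions on $F'$. It suffices to treat $\deg \xi' \le c$. The scheme $\xi'$ is a union of curvilinear schemes at smooth points of $(D \cap S)_{\mathrm{red}}$, each of length at most the multiplicity of the component on which it lies. Fix the components and the lengths. All curvilinear schemes of this type lie in $D$, and they form an irreducible family of dimension $\deg \xi'$. A general one imposes the expected number of conditions on $F'$: in characteristic zero this is already true for jets along the components at general points. Each of these schemes imposes $\deg \xi'$ conditions on $|h'A|$, so a general $C_i$ contains none of the exceptional ones. This proves the claim.

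There are only finitely many subdivisors at each stage. So, choosing the curves successively, we obtain:
\begin{equation} \label{GenPos}
\parbox{0.8\textwidth}{If $\xi_i' \le \xi_i$ and $\sum \deg \xi'_i \ge c$, then no non-zero element of $F$ vanishes on all the $\xi_i'$.}
\end{equation}

\emph{Step 2: Counting.} Suppose that the point of $\Aff^\circ$ just chosen is special. We may take $G$ to be a non-zero element of $F \otimes \UU$. Fix an index $i$ and drop it from the notation. We modify $G$ by operating on its $i^{\text{th}}$ factor only, which preserves the conditions involving the other indices.

At each stage we have a subspace $W$ with $V(-\xi) \subseteq W \subseteq V$, a divisor $\xi' \le \xi$, and an element $G \neq 0$ whose $i^{\text{th}}$ factor lies in $\Lambda^{j'}W^*$. Writing $x_W$ for the image of $x$ in $L_e \otimes W^*$, we require that on $C$:
\begin{center}
$x_W$ and $G$ vanish on $\xi'$, \quad and \quad $x_W \wedge G$ vanishes on $\xi + \xi'$.
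\end{center}
Initially $W = V$, $\xi' = 0$ and $j' = j$.

If $W \neq V(-\xi)$, choose a point $y$ at which the order $o$ of $x_W$ is less than the multiplicity $m$ of $\xi$. In a local coordinate $t$ at $y$, write $x_W = t^o z$. Put $z_0 = z(0) \neq 0$, and let $W_1 \subset W$ be the kernel of $z_0$. There are two cases.

Suppose first that $G$ restricts to zero on $W_1$. Then $G = z_0 \wedge G_1$, where $G_1$ has its $i^{\text{th}}$ factor in $\Lambda^{j'-1}W_1^*$. The triple $(W_1, \xi', G_1)$ satisfies the requirements.

Otherwise let $G_1 \ne 0$ be the restriction of $G$ to $W_1$, and let $v \le o$ be the multiplicity of $\xi'$ at $y$. We can write $z \wedge G = t^{m+v-o}E$ with $E$ regular. Since $m > o$, the coefficient of $t^v$ in $G$ is divisible by $z_0$. So $G_1$ vanishes to order $v+1$ at $y$. Since $z \wedge E = 0$, the value $E(0)$ is also divisible by $z_0$. So $x_{W_1} \wedge G_1$ vanishes to order $m+v+1$ at $y$. As $v + 1 \le o+1 \le m$, the triple $(W_1, \xi' + y, G_1)$ satisfies the requirements.

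By \eqref{rank} this process runs for $\chi_D(Y,e)$ steps, and the first case occurs at most $j$ times. At the end, therefore, $\deg \xi' \ge \chi_D(Y,e) - j$. Carrying this out for every $i$ produces a non-zero element of $F$ that vanishes on all the $\xi_i'$. In view of \eqref{Deficient}, this contradicts \eqref{GenPos}.
\end{proof}

\section{The support of a syzygy along a curve}

In this section we fix a test family that satisfies \eqref{Deficient} for every $D \in \DD$, with its generic point $\uu \in \Aff^\circ$. We also fix a generic complete intersection curve $C$, none of whose equations occurs in $\uu$, and an integer $j$ with $1 \le j \le (\delta + \frac14)h^{n-1}$. Define
\[ \Sigma \ = \ \big\{ (Z,\vv) \in C_j \times \Aff^\circ \ \big| \ Z \text{ is close to some } D \in \DD \text{ for which } \vv \text{ is special} \big\}. \]
This set is closed, since $\DD$ is projective. By Lemma \ref{Extension}(i) and Proposition \ref{NonSpecial},
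\begin{equation} \label{Moves}
\Sigma \ \text{ contains no fibre } \ \{Z\} \times \Aff^\circ.
\end{equation}
Denote by $\Sigma_\uu \subseteq C_j$ its fibre over $\uu$.

Consider states $s$ whose active pieces include the test family and a piece $(C,e,j)$, with $e$ arbitrary. Write $s_C$ for the component on $C$. We say that $s$ is \emph{$T$-linked} if $e \ge d_0 + T$ and the following holds for all $t \le T$ and $\Theta \in H^0(X,aA) \otimes \RR_t$: whenever $(\Theta s)_C$ is a constant $G$, the whole state $\Theta s$ is the constant $G$. If $s$ is $T$-linked and $\varphi \in \RR_t$, then $\varphi s$ is $(T-t)$-linked. We say that $\varphi$ \emph{kills} $s$ if $(\varphi s)_C$ is constant.

\begin{proposition} \label{Support}
Let $\varphi \in \RR$ be homogeneous of positive degree and vanish on $\Sigma_\uu$. There are integers $N$ and $T$, independent of $d$ and of the other pieces, such that $\varphi^N$ kills every $T$-linked state.
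\end{proposition}

\begin{proof}
We begin with the description of sections on $C$ from \cite{Voisin} and \cite{EL3}. Let $\ZZ \subset C \times C_j$ be the universal divisor, and write $q$ and $\pi$ for the projections to $C$ and $C_j$. For $B' = B$ or $B + aA$, put
\[ \GG_{B'} \ = \ R^1\pi_*\big( q^*(K_C - B') \otimes \OO(-\ZZ) \big). \]
The fibre of this sheaf at $Z$ is $H^0(C,B'+Z)^*$. There is an exact sequence
\[ 0 \lra \FF_{B'} \lra \GG_{B'} \lra H^0(C,B')^* \otimes \OO_{C_j} \lra 0, \]
in which $\FF_{B'}$ is the image of $\pi_*\big(q^*(K_C - B')|_\ZZ\big)$. For large $e$ one has $q_*\big(\pi^*\NN_e(-\ZZ)\big) = \Lambda^j Q^*$, and the higher direct images vanish. So Serre duality, the Leray spectral sequence and Serre vanishing give
\begin{equation} \label{Sym}
H^0(C, B' \otimes \Lambda^j Q) \ = \ H^0(C_j, \GG_{B'} \otimes \NN_e)^* \qquad (e \gg 0).
\end{equation}
This identification is compatible with the operators of \S 1. By \eqref{Kodaira}, the constant sections are exactly the functionals that vanish on $H^0(\FF_{B'} \otimes \NN_e)$.

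Say that a homogeneous ideal $I \subseteq \RR$ kills $s$ if a fixed finite set of generators does. Call $I$ \emph{good} if there are $N$ and $T$ such that $\varphi^N$ kills every $T$-linked state killed by $I$. The choice of generators does not affect this notion. An ideal that contains a good ideal is good. A product $II'$ of good ideals is also good: if it kills $s$, then $I$ kills $fs$ for each generator $f$ of $I'$, so that $I'$ kills $\varphi^N s$.

We must show that the zero ideal is good. If not, choose $I$ maximal among the homogeneous ideals that are not good. Then $I$ is prime and $\varphi \notin I$. So $I$ is the ideal of an irreducible subvariety $\Pi \subseteq C_j$ on which $\varphi$ is not identically zero. We will find a homogeneous $\psi \notin I$ that kills every $T$-linked state killed by $I$, for large $T$. Since $I + (\psi)$ is good, this will show that $I$ is good, a contradiction.

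\emph{Step 1: Clearing poles.} We have $h^0(X,aA) > j$. So for some $t$ there is an element $\Theta \in H^0(X,aA) \otimes \RR_t$ that is not identically zero on $\Pi$ and that vanishes on the scheme $\ZZ \times_{C_j} \Pi$. Choose a point $Z \in \Pi$ at which both $\varphi$ and $\sigma = \Theta(Z)$ are non-zero. In particular $Z \notin \Sigma_\uu$.

Multiplication by $\Theta$ maps $\FF_{B+aA} \otimes \SSS^{-t}$ into $\mathcal{I}_\Pi \cdot \FF_B$. Let $s$ be a $T$-linked state killed by $I$. If $T$ is large, Serre vanishing shows that the functional $s_C$ vanishes on $H^0(\mathcal{I}_\Pi \FF_B \otimes \NN_e)$. Hence $(\Theta s)_C$ is a constant $G$. As $s$ is linked, we obtain the equations
\begin{equation} \label{Relations}
\Theta s_C = G, \qquad \Theta s_{\alpha_i} = G \quad \text{for all } i.
\end{equation}

\emph{Step 2: The equations as a sheaf.} Let $\UU_i$ be the bundle on $Y_i$ obtained from $\UU$ by replacing the $i^{\text{th}}$ factor with $\Lambda^{j_i}Q_{\alpha_i}$. Put $E_i = H^0(Y_i, B \otimes \UU_i)$ and $E_i' = H^0(Y_i, (B+aA) \otimes \UU_i)$. Consider the sheaves on $C_j$
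\begin{align*}
\mathcal{A} \ &= \ (\GG_B \otimes \UU^*) \ \oplus \ \big(H^0(B+aA)^* \otimes \UU^* \otimes \SSS^{-t}\big) \ \oplus \ \bigoplus_i E_i^* \otimes \OO, \\
\mathcal{A}' \ &= \ \Big( (\GG_{B+aA} \otimes \UU^*) \ \oplus \ \bigoplus_i E_i'^* \otimes \OO \Big) \otimes \SSS^{-t}.
\end{align*}
The transpose of the linear system \eqref{Relations} is a map $\mathcal{A}' \to \mathcal{A}$. Let $\KK$ be its cokernel. None of these sheaves depends on $e$ or on $s$.

By \eqref{Sym}, the collection $(s_C, G, s_{\alpha_i})$ is a linear map from $H^0(\mathcal{A} \otimes \NN_e)$ to the product of the remaining factors of $\WW$. By \eqref{Relations} and Serre vanishing, it factors through $H^0(\KK \otimes \NN_e)$ when $T$ is large. The constant solutions of \eqref{Relations} define a surjection
\[ \rho : \KK \lra H^0(B)^* \otimes \UU^* \otimes \OO_{C_j}, \]
and $\ker \rho$ contains the image of $\FF_B \otimes \UU^*$.

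\emph{Step 3: The fibre at $Z$.} The fibre of $\KK$ at $Z$ is dual to the space of solutions of
\[ \sigma f = g, \qquad \sigma f_i = g \quad \text{for all } i, \]
where $f \in H^0(C,B+Z) \otimes \UU$, $g \in H^0(X,B+aA) \otimes \UU$ and $f_i \in E_i$. We claim that every solution is constant.

Suppose that $f \notin H^0(C,B) \otimes \UU$. By Lemma \ref{Extension}, applied to each component, $Z$ is close to a unique $D \in \DD$, and $g/\sigma = g_1/\sigma_D$ for some $g_1 \in H^0(X,B+D) \otimes \UU$ not divisible by $\sigma_D$. By \eqref{Kodaira}, $\sigma$ does not vanish identically on $Y_i$. So the image of $g_1$ in $(B+D) \otimes \UU_i$ is $\sigma_D f_i$, and $x_i \wedge g_1$ vanishes on $D \cap Y_i$. Thus $\uu$ is special for $D$, contradicting $Z \notin \Sigma_\uu$. Hence $f$ is a constant $\omega$. It follows from \eqref{Kodaira} that $g = \sigma\omega$ and $f_i = \omega$, as claimed.

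Thus $\rho$ is an isomorphism on the fibres at $Z$. Its target is locally free, so by Nakayama's lemma it is an isomorphism near $Z$. Choose a homogeneous $\psi \in \RR$ that annihilates $\ker \rho$ and has $\psi(Z) \neq 0$. Then $\psi \notin I$, and $(\psi s)_C$ vanishes on the sections of $\FF_B \otimes \UU^* \otimes \NN_{e - \deg \psi}$. In other words, $\psi$ kills $s$.
\end{proof}

\section{Proof of Theorem \ref{ThmA}}

We assemble the results of the previous sections by splitting a syzygy repeatedly. To \emph{peel} a light active piece \emph{down to level} $e_* \ge d_0$ means to split it, and then to split its successive remainders, for as long as they are light and have degree at least $e_* + h$. This replaces the piece by a final remainder and a collection of pieces of dimension one less, which we call its \emph{slices}.

\begin{lemma} \label{Markov}
There is a constant $c_1 > 0$, independent of $d$, with the following property. Let $(Y,e,j)$ be an active piece with $\dim Y \ge 2$, with $e$ large, and with density at most $\delta + \theta$, where $0 \le \theta \le \frac14$. Peel it down to a level $e_* \le \eta e$. Then at least $c_1 e$ of its slices have degree at least $\eta e$ and density at most $\delta + \theta + \frac{1}{4n}$.
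\end{lemma}

\begin{proof}
Stop at the first remainder $(Y,e',j')$ that is not light or has $e' < \eta e + h$. Put $w = w(Y,e)$ and $w' = w(Y,e')$. The slices produced so far have degree at least $\eta e$. By the convexity of $e^{\dim Y - 1}$, the sum of their values of $w(\cdot,\cdot)$ is at least $w - w'$.

If the remainder is not light, then $w' \le w(\delta+\theta)/(\delta+1)$ and $j - j' \le (\delta+\theta)(w - w')$. Otherwise $w' \le 2\eta w$ and $j - j' \le (\delta+\theta)w$. In either case $w - w'$ is at least a fixed positive multiple of $w$, and the weighted average of the densities of the slices is at most
\[ \frac{\delta+\theta}{1-2\eta} \ \le \ \delta + \theta + \frac{1}{8n}. \]
So a fixed positive proportion of the total weight is carried by slices of density at most $\delta + \theta + \frac{1}{4n}$. Each slice has weight at most $nhw/e$, and the lemma follows.
\end{proof}

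\begin{proof}[Proof of Theorem \ref{ThmA}]
Suppose that $K_{p,1}(X,B;L_d) \neq 0$ for some $p > \ell(d)$, and put $k = r_d - p$. The inequality $p > \ell(d)$ says that
\begin{equation} \label{Shortage}
\chi_D(X,d) - k \ \ge \ c(D) \qquad \text{for all } D \in \DD.
\end{equation}
By \eqref{chi}, the piece $(X,d,k)$ has density at most $\delta + \frac{1}{4n}$. By \eqref{Kp1} there is a non-constant state $s^0$, defined over $\kk$, on the system consisting of this one piece. In what follows, \emph{bounded} means bounded independently of $d$.

\emph{Step 1: The test family.} Call $\chi_D(Y,e) - j$ the \emph{$D$-deficiency} of a piece $(Y,e,j)$. It depends only on the numerical class of $D$, and it is additive under splitting. By \eqref{chi}, a piece of positive deficiency is light. Let $c_*$ be the maximum of $c(D)$ on $\DD$.

Peel the root down to level $d_0$. For each numerical class in $\DD$, select at most $c_*$ of the resulting pieces, all of positive $D$-deficiency, whose deficiencies add up to at least the minimum of $c_*$ and the deficiency of the piece that was peeled. Treat the selected pieces as follows.
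\begin{itemize}
\item A selected remainder is light, so it has degree less than $d_0 + h$. Put it in the test family.
\item For a selected slice of dimension one, lower its degree to $d_0$ by Lemma \ref{Lowering}. This does not change its deficiency. Put it in the test family.
\item For a selected slice of dimension at least two, peel it down to level $d_0$ and repeat the selection.
\end{itemize}
By \eqref{Shortage}, the resulting test family satisfies \eqref{Deficient} for every $D \in \DD$. It has a bounded number of members, and their values of $e_i$ and $j_i$ are bounded. So only finitely many combinatorial types occur as $d$ varies. Let $\uu \in \Aff = H^0(X,hA)^\nu$ be the tuple of its equations.

\emph{Step 2: Many curves.} By Lemma \ref{Markov}, at least $c_1 d$ slices of the root have degree at least $\eta d$ and density at most $\delta + \frac{2}{4n}$. Discard the boundedly many that were selected in Step 1. If $n \ge 3$, peel each of the others down to $\eta$ times its degree, apply Lemma \ref{Markov} again, and continue until the dimension drops to one.

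We arrive at a non-constant state $s$ and at least $c_2 d^{n-1}$ active pieces $(C,e,j)$, where $c_2 > 0$ is independent of $d$, with the following properties:
\begin{itemize}
\item $C$ is a curve, none of whose equations occurs in $\uu$;
\item $j \le (\delta + \frac14)h^{n-1}$;
\item this piece and all its ancestors other than the root have degree at least $\eps d$.
\end{itemize}
Call these the \emph{marked} curves.

Fix a marked curve $C$. We can apply Lemma \ref{Propagation}(ii) along the path from $C$ to the root, and then Lemma \ref{Propagation}(i) from the root to all the active pieces. This shows that $s$ is $\lfloor \eps d/2 \rfloor$-linked with respect to $C$. It also shows that if $\varphi \in \RR$ has degree at most $\eps d/2$ and kills $s$, then $\varphi s$ is constant, so that $\varphi\Gamma_s = 0$. In particular $j \ge 1$, since otherwise $s_C$ would be constant by \eqref{Kodaira}.

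\emph{Step 3: Dependence on $\uu$.} Lemmas \ref{Splitting} and \ref{Lowering} express $\Gamma_s$ in terms of $\Gamma_{s^0}$. Namely, each piece $\alpha$ of the final system has a multiplier $g_\alpha \in H^0(X,(d - e_\alpha)A)$, which is a product of distinct equations and of sections defined over $\kk$. For arguments $\tau_{\alpha,l} \in H^0(X,L_{e_\alpha})$ one has
\begin{equation} \label{Formula}
\Gamma_{s^0}\big( \ldots, g_\alpha \tau_{\alpha,l}, \ldots \big) \ = \ \pm \, g_{\mathrm{root}}(y_0) \cdots g_{\mathrm{root}}(y_b) \cdot \Gamma_s\big( \ldots, \tau_{\alpha,l}|_{Y_\alpha}, \ldots \big).
\end{equation}
On the left-hand side, replace the equations in $\uu$ by a variable point $\vv \in \Aff$. We obtain a polynomial $\Psi(\vv)$ with values in a fixed space of multilinear forms. It satisfies
\[ \Psi(\uu) \neq 0, \qquad \deg \Psi \ \le \ M := \nu(k+b+1) \ = \ O(d^{n-1}). \]
Its coefficients lie in the algebraic closure $\kk'$ of the field generated by $\kk$ and the equations not in $\uu$. Since $\uu$ is generic over $\kk'$, any polynomial identity over $\kk'$ that holds at $\uu$ holds for all $\vv$.

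For instance, by \eqref{Formula}, $\Psi(\uu)$ depends on the arguments attached to a marked curve only through their restrictions to that curve. So the same is true of $\Psi(\vv)$ for all $\vv$. The rings $\RR$ of the marked curves therefore act on $\Psi$, and these actions commute.

\emph{Step 4: Operators that kill $\Psi$.} For each marked curve $C$, choose finitely many elements $\Phi \in \RR_t \otimes \CC[\Aff]$, with $t > 0$, that cut out the set $\Sigma \subseteq C_j \times \Aff^\circ$ of \S 3. We can take them to be defined over the algebraic closure of the field generated by $\kk$ and the equations of $C$. Replace them by a common power. Then Proposition \ref{Support} and Step 2 give $\Phi(\uu)\Psi(\uu) = 0$ for $d \gg 0$. Hence
\begin{equation} \label{Identity}
\Phi(\vv)\,\Psi(\vv) \ = \ 0 \qquad \text{for all } \vv \in \Aff.
\end{equation}

Put $J = (\delta+1)h^{n-1} + 1$, and choose generic points $\vv_1, \ldots, \vv_J \in \Aff$. By \eqref{Moves}, a generic fibre of $\Sigma$ contains no given irreducible subvariety of $C_j$. Since $J > \dim C_j$, the sections $\Phi(\vv_l)$, taken over all $\Phi$ and $l$, have no common zero on $C_j$. So by Serre vanishing the map that they define,
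\begin{equation} \label{Onto}
\bigoplus H^0(C_j, \NN_{e-t}) \lra H^0(C_j, \NN_e),
\end{equation}
is surjective for $e \ge e_1$.

There are finitely many possibilities for $j$ and for the type of the test family, and configurations of the same type are conjugate over $\kk$. We may therefore make all these choices so that $t$, $e_1$ and the required lower bound on $d$ are independent of the marked curve and of $d$.

\emph{Step 5: Conclusion.} By \eqref{Onto}, if a non-zero multilinear form has degree at least $e_1$ at a marked curve, then one of the operators $\Phi(\vv_l)$ of that curve does not annihilate it. Starting with $\Psi$, apply such operators one after another, always keeping the result non-zero. Each marked curve has degree at least $\eps d$, so the number of operators that can be applied is at least a positive constant times $d^n$. For $d \gg 0$ this exceeds $JM$. Hence some index $l$ is used at least $M+1$ times. Since the operators commute, there are $\Phi_0, \ldots, \Phi_M$ such that
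\[ \Phi_0(\vv_l) \cdots \Phi_M(\vv_l) \, \Psi(\vv) \]
is a non-zero polynomial in $\vv$. Its degree is at most $M$. On the other hand, by \eqref{Identity} it equals
\[ \prod_{i=0}^M \big( \Phi_i(\vv_l) - \Phi_i(\vv) \big) \, \Psi(\vv), \]
which vanishes to order at least $M+1$ at $\vv_l$. This contradiction completes the proof.
\end{proof}

\begin{remark}
The last step is a form of the Dedekind--Mertens lemma on the content of a product of polynomials. Neither it nor the Noetherian induction of \S 3 has been made effective, and the proof gives no explicit bound for $d$. For curves, effective bounds are known; see \cite{Rathmann}.
\end{remark}

\section{A non-vanishing theorem}

It remains to exhibit a syzygy in position $\ell(d)$ and to deduce the corollaries. Here $n \ge 1$ is arbitrary. The construction adapts that of Green and Lazarsfeld \cite[Appendix]{Green}.

\begin{proof}[Proof of Theorem \ref{ThmB}]
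Fix $D \in \DD$, and put $c = c(D)$, $L = L_d$ and $V = H^0(X,L)$. For $d \gg 0$ the space $V_D = H^0(D,L)$ is a quotient of $V$. Let $m$ be its dimension, and let $\omega$ generate $\Lambda^m V_D^* \subseteq \Lambda^m V^*$. Choose a basis $g_1, \ldots, g_c$ of a complement to $\sigma_D H^0(B)$ in $H^0(B+D)$. Choose also a section $\tau \in H^0(L - B - D)$ that vanishes on no component of $D$. The sections $v_i = \tau g_i$ are linearly independent in $V_D$.

Put $k = m - c + 1$, and let $\omega_i \in \Lambda^k V_D^*$ be the contraction of $\omega$ with $v_1 \wedge \cdots \widehat{v_i} \cdots \wedge v_c$. The $\omega_i$ are linearly independent. Define
\[ G \ = \ \sum_i (-1)^i g_i \otimes \omega_i \ \in \ H^0(B+D) \otimes \Lambda^k V^*. \]
Along $D$ the section $x$ takes values in $V_D^*$. Writing $\iota_x$ for contraction with $x$, we see that on $D$ the section $\tau G$ is, up to sign, the contraction of $\omega$ with $\iota_x(v_1 \wedge \cdots \wedge v_c)$. So $\tau \cdot (x \wedge G)$ is, up to sign, the contraction of $\omega$ with $\iota_x\iota_x(v_1 \wedge \cdots \wedge v_c) = 0$. As $\tau$ is not a zero-divisor on $D$, the section $x \wedge G$ vanishes on $D$. Therefore $G/\sigma_D$ defines a regular section of $B \otimes \Lambda^k Q$.

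Suppose that this section came from $\omega' \in H^0(B) \otimes \Lambda^k V^*$. Then $x \wedge (G - \sigma_D\omega') = 0$, and \eqref{Green} gives $G = \sigma_D \omega'$ for $d \gg 0$. This contradicts the choice of the $g_i$. By \eqref{Kp1}, it follows that $K_{p,1}(X,B;L) \neq 0$ for
\[ p \ = \ r_d - k \ = \ h^0(L - D) + c - 2. \]
Finally, a single $D \in \DD$ computes $\ell(d)$ for all large $d$, because only finitely many polynomials $\chi(L_d - D) + c(D)$ occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
For $B = \OO_X$ we have $c(D) = h^0(D) - 1$. So $\ell(d)$ is the largest value of $h^0(D) + h^0(L_d - D) - 3$ for $D \in \DD$. By the Green--Lazarsfeld theorem and Theorem \ref{ThmA}, no other decomposition of $L_d$ gives a larger value. It remains to note that $K_{0,1}(X;L_d) = 0$ and that the linear strand has no gaps: by minimality of the resolution, if $K_{p,1}(X;L_d) = 0$ for some $p \ge 1$, then $K_{p+1,1}(X;L_d) = 0$.
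\end{proof}

\begin{proof}[Proof of Corollary \ref{CorD}]
Since $H^{n-1}(X,B) = 0$, Green's duality theorem \cite[2.c.6]{Green} shows that for $d \gg 0$
\[ K_{p,n}(X,B;L_d)^* \ \cong \ K_{r_d - n - p,1}(X,K_X - B;L_d). \]
Moreover $H^1(X,K_X - B) = 0$. So adjunction and duality on $D$ give
\[ h^0(K_X - B + D) - h^0(K_X - B) \ = \ h^{n-1}(D,B). \]
Now apply Theorems \ref{ThmA} and \ref{ThmB} to $K_X - B$.
\end{proof}

\begin{remark} \textbf{(Veronese varieties).}
Take $X = \PP^n$ with $n \ge 2$, and $B = \OO(b)$ for a fixed $b \ge 0$. The members of $\DD$ are the hyperplanes, so for $d \gg 0$ the last non-zero group $K_{p,1}$ occurs at
\[ p \ = \ \binom{d+n-1}{n} + \binom{n+b}{n-1} - 2. \]
The divisors in Corollary \ref{CorD} are the hypersurfaces of degree $n+1+b$, so the first non-zero group $K_{p,n}$ occurs at
\[ p \ = \ \binom{d+n}{n} - \binom{d-b-1}{n} - n. \]
These are the values conjectured in \cite{EL2}.
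\end{remark}

\begin{remark} \textbf{(The other rows).}
Park \cite{Park2} showed that for $d \gg 0$ the non-zero groups $K_{p,q}(X,B;L_d)$ of each weight $1 \le q \le n$ occupy an interval of values of $p$. One may hope that for $q \geq 2$ the endpoints are likewise computed by Hilbert polynomials of subschemes of least degree, now of higher codimension. The argument above uses in an essential way that syzygies of weight one are sections of a vector bundle, and it does not address the rows with $1 < q < n$.
\end{remark}

\end{document}
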